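\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\G{\mathbb G}
\def\E{\mathcal E}
\def\one{\mathbf 1}
\DeclareMathOperator{\hdim}{dim_{\mathrm H}}
\DeclareMathOperator{\lct}{lct}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{nt}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\title{Hausdorff dimension of recurrence sets inside Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a toral endomorphism with irreducible characteristic polynomial, and let $K$ be a missing digit set whose base is multiplicatively independent of the eigenvalues. For all small $\alpha>0$ we find the Hausdorff dimension of
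\[
\{\,x\in K:\|T^nx-x\|<e^{-\alpha n}\text{ for infinitely many }n\,\}
\]
and of the corresponding shrinking target sets. In particular, the formula conjectured by Bugeaud and Durand for dyadic approximation in the middle-third Cantor set holds for all small exponents.
\end{abstract}

\maketitle

\section{Introduction}

In a measure preserving system on a separable metric space, almost every orbit comes back arbitrarily close to its starting point. Boshernitzan \cite{Bo} showed that in finite dimension it does so at a polynomial rate. Points that return exponentially fast are usually exceptional, and are measured by Hausdorff dimension. Let $A$ be a $d\times d$ integer matrix, $T(x)=Ax\pmod 1$ and $r_n=e^{-\alpha n}$. The recurrence set is
\[
E=\{\,x\in\T^d:\|T^nx-x\|<r_n\text{ for infinitely many }n\,\}.
\]
Hu and Persson determined its dimension for hyperbolic automorphisms of $\T^2$.

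\begin{theorem}[\cite{HP}]\label{thm:HP}
If $d=2$, $|\det A|=1$ and $A$ has an eigenvalue with $|\lambda|>1$, then
\[
\hdim E=\min\Bigl\{\frac{2\log|\lambda|}{\alpha+\log|\lambda|},\frac{\log|\lambda|}{\alpha}\Bigr\}.
\]
\end{theorem}

Expanding matrices were treated by Hu and Li \cite{HuLi}, and \cite{HHL} surveys the subject.

The points of $E$ are those well approximated by periodic points, which are rational. Mahler asked how well the points of a Cantor set can be approximated by rationals. In the present setting, the question is how $E$ meets a set
\[
K=\Bigl\{\,\sum_{j\ge1}a_jb^{-j}:a_j\in D\,\Bigr\},\qquad b\ge2,\quad D\subset\{0,\dots,b-1\}^d,
\]
which is in general not invariant under $T$. The basic case is the middle-third Cantor set $K_3$. For an integer $a\ge2$ and irrational $x$, let $v_a(x)$ be the supremum of those $v$ for which $\|a^nx\|<a^{-vn}$ infinitely often. Levesley, Salp and Velani \cite{LSV} settled the case $a=3$. For the other bases, Bugeaud and Durand proposed the following.

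\begin{conjecture}[{\cite[Conjecture 2(2)]{BD}}]\label{conj}
If $a$ is not a power of $3$ and $0\le v\le\log2/\log(3/2)$, then
\[
\hdim\{\,x\in K_3:v_a(x)\ge v\,\}=\frac1{v+1}+\frac{\log2}{\log3}-1.
\]
\end{conjecture}

Most work on dyadic approximation in $K_3$ concerns the Cantor measure, and hence polynomial rates. After partial results in \cite{ACY,Ba,DLWW}, Chow and Yu \cite{CY} proved the zero--one law conjectured by Velani. For approximation by all rationals, which is a different problem, see \cite{HeLiao}. We know of no earlier proof that $K_3$ contains even one irrational $x$ with $v_2(x)>0$.

Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be a non-singular $d\times d$ integer matrix with irreducible characteristic polynomial, and let $\lambda$ be an eigenvalue of largest modulus. Assume that $\lambda$ and $b$ are multiplicatively independent and that $D$ lies in no affine hyperplane. Then there is $\alpha_0>0$ such that for $0<\alpha<\alpha_0$,
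\[
\hdim(E\cap K)=s_0,\qquad\text{where}\quad s_0=\hdim K-\frac{d\alpha}{\alpha+\log|\lambda|}.
\]
For every sequence $(y_n)$ in $\T^d$, the same formula holds with $E$ replaced by
\[
\{\,x\in\T^d:\|T^nx-y_n\|<r_n\text{ for infinitely many }n\,\}.
\]
Moreover, the intersection of $K$ with countably many sets of these two kinds has dimension equal to the infimum of the corresponding numbers $s_0$.
\end{theorem}

The formula is continuous in $\alpha$, so taking $A=(a)$ and $\alpha=v\log a$ gives the next statement.

\begin{corollary}
For every integer $a\ge2$ that is not a power of $3$, there is $v_0>0$ such that Conjecture~\ref{conj} holds for $0\le v<v_0$.
\end{corollary}

\begin{remark}
The matrices of Theorem~\ref{thm:HP} satisfy our hypotheses in every base, since $\lambda$ is a unit. For them, $\hdim(E\cap K)=\hdim E+\hdim K-2$ when $\alpha$ is small. This covers, for instance, the cat map and the Sierpi\'nski carpet.
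\end{remark}

\begin{remark}
We do not compute $\alpha_0$, and the value given by the proof is small. Our method does not reach the whole range of $v$ in Conjecture~\ref{conj}.
\end{remark}

To treat both kinds of sets at once, we write them as $E=\limsup\E_n$, where
\[
\E_n=\{\,x:\|M_nx-y_n\|<r_n\,\},
\]
and either $M_n=A^n-I$ and $y_n=0$, or $M_n=A^n$. Let $\mu$ be the natural measure on $K$. The main task is to prove that $\mu(\E_n)=r_n^de^{o(n)}$.

The lower bound is the difficult half. A direct Fourier argument would need $2^n$ to have many more non-zero ternary digits than it is known to have. We instead solve the inequality $\|M_nx-y_n\|<r_n$ in admissible digits by a theorem on lattice points in a cube, which we prove with tools from complex geometry. An entropy argument then turns existence into a count with the right exponent.

Section~\ref{sec:digits} contains the arithmetic input, and Section~\ref{sec:upper} the upper bound. Section~\ref{sec:cube} is about lattice points in a cube and can be read on its own. The lower bound is proved in Section~\ref{sec:lower}.

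\begin{nt}
We write $|\cdot|$ for the maximum norm, $|\cdot|_1$ and $|\cdot|_2$ for the $\ell^1$ and Euclidean norms, and $\|x\|$ for the distance to $\Z^d$. We use $f\lesssim g$ for $f\le Cg$ with $C$ independent of $n$. Intervals of digit positions consist of integers. Kronecker's theorem gives $|\lambda|>1$, and we put $L=\lfloor n\log_b|\lambda|\rfloor$.
\end{nt}

\section{Digits of the frequencies}\label{sec:digits}

The Fourier expansion of $\E_n$ involves the vectors $M_n^tk$, $k\in\Z^d$. We show that their base $b$ expansions cannot be constant on a few long intervals. The tool is a consequence of the subspace theorem.

\begin{theorem}[{Evertse \cite[Theorem 2]{Ev}}]\label{thm:Ev}
Let $F$ be a number field, $S$ a finite set of places containing the infinite ones, $m\ge1$ and $\varepsilon>0$. There is $c>0$ with the following property. If $x_0,\dots,x_m$ are integers of $F$ with sum zero and no vanishing proper subsum, and all their conjugates have modulus at most $X$, then
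\[
\prod_{v\in S}\frac{|x_0|_v\cdots|x_m|_v}{\max_i|x_i|_v}\ge cX^{-\varepsilon}.
\]
Here the absolute values are normalised so that $\prod_{v\mid\infty}|x|_v=|N_{F/\mathbb Q}(x)|$ and the product formula holds.
\end{theorem}

\begin{lemma}\label{lem:digits}
There are $\eta_0,\beta_0,C_1>0$, depending only on $A$ and $b$, with the following property. Let $M,C\ge1$ and $0<\beta\le\beta_0$, and let $n$ be large in terms of these. Suppose that $k\in\Z^d$, $0<|k|\le e^{\beta n}$, and that $(J_i-\ell_i,J_i]$, $1\le i\le M$, are disjoint intervals in $((1-\eta_0)L,L]$ with
\[
\|b^{-J_i}M_n^tk\|\le Cb^{-\ell_i}\qquad(1\le i\le M).
\]
Then $\sum_i\ell_i\le C_1\beta n$.
\end{lemma}

\begin{proof}
Put $\xi=(A^t)^nk$ and $F=\mathbb Q(\lambda)$. An eigenvector gives an injective homomorphism $\psi$ from $\Z^d$ to the integers of $F$ with $\psi(A^tu)=\lambda\psi(u)$. All conjugates of $\psi(u)$ are $O(|u|)$, so $|\psi(k)|\gtrsim|k|^{1-d}$. Since $A$ is diagonalisable,
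\begin{equation}\label{eq:size}
b^Le^{-d\beta n}\lesssim|\xi|\lesssim b^Le^{\beta n}.
\end{equation}

Assume that $J_1<\dots<J_M$. For small $\eta_0$ and $\beta_0$ we have $|k|\le b^{J_i-\ell_i}$. Hence there are $w_i\equiv\xi\pmod{b^{J_i}}$ with $|w_i|\lesssim b^{J_i-\ell_i}$. Put $J_0=0$, $w_0=0$, $w_{M+1}=\xi$ and $u_i=w_{i+1}-w_i$. Then
\[
\xi=\sum_{i=0}^Mu_i,\qquad u_i\in b^{J_i}\Z^d,\qquad |u_i|\lesssim b^{J_{i+1}-\ell_{i+1}}\quad(i<M).
\]
Take a minimal set $I$ with $\xi=\sum_{i\in I}u_i$, and let $h=\max I$.

We claim that $0\in I$. Otherwise $\xi=b^{J_1}u$ with $u\in\Z^d$. By \eqref{eq:size}, the logarithmic height of $\lambda^nb^{-J_1}=\psi(u)/\psi(k)$ is then at most $C'(\eta_0+\beta_0)n$, where $C'$ depends only on $A$ and $b$. By multiplicative independence, the height of $\lambda^ib^j$ extends to a norm in $(i,j)\in\R^2$, so this height is at least $cn$. This is impossible for small $\eta_0$ and $\beta_0$.

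If $h<M$, then $|\xi|\lesssim b^{J_{h+1}-\ell_{h+1}}$, and \eqref{eq:size} gives $\sum_{i>h}\ell_i\le d\beta n/\log b+O(1)$.

For the other intervals, apply Theorem~\ref{thm:Ev} to $-\psi(\xi)$ and the $\psi(u_i)$, $i\in I$, with $S$ the places dividing $b\lambda\infty$. At each place the quotient in the theorem is at most the product with any one factor omitted. Omit $\psi(u_h)$ at the infinite places and $\psi(u_0)$ at the finite ones. Since $\lambda$ is an $S$-unit, we get for large $n$ that
\[
e^{-\beta n}\lesssim e^{d\beta n}\prod_{i\in I\setminus\{h\}}b^{d(J_{i+1}-\ell_{i+1})}\prod_{i\in I\setminus\{0\}}b^{-dJ_i}\le e^{d\beta n}b^{-d(\ell_1+\dots+\ell_h)}.
\]
The lemma follows.
\end{proof}

\section{The upper bound on $\hdim(E\cap K)$}\label{sec:upper}

Fix $0<\eta\le\eta_0$, to be specified in Section~\ref{sec:final}, and let $\Omega=(L-\lfloor\eta L\rfloor,L]$. From now on, ``$\alpha$ is small'' means small in terms of $A$, $b$, $D$ and $\eta$. For a finite set $I$ of positions and $a\in D^I$, put
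\[
\phi(a)=\sum_{j\in I}b^{-j}M_na_j\in\T^d.
\]

\begin{proposition}\label{prop:upper}
Let $\alpha$ be small. Uniformly in $y\in\T^d$ and in intervals $I\subset\Omega$ with $\#I\ge\eta L/4$,
\[
\#\{\,a\in D^I:\|\phi(a)-y\|\le r_n\,\}\le(\#D)^{\#I}\,r_n^d\,e^{o(n)}.
\]
\end{proposition}

The proof compares admissible digits on all of $I$ with unrestricted digits on a random union of subintervals. This is in the spirit of Samorodnitsky's inequality \cite{Sa}.

Fix $a_0\in D$, and write the lattice generated by $D-a_0$ as $P\Z^d$. Let $\varpi$ be the uniform measure on $P^{-1}(D-a_0)$. Let $\varpi_\ell$ be the law of $\sum_{i<\ell}b^i\epsilon_i$, where the $\epsilon_i$ are independent with law $\varpi$. The next lemma is the $L^q$-improving property of Cantor measures, and its proof follows \cite{Ob,BJJ}.

\begin{lemma}\label{lem:hyper}
There is $q\in(1,2)$ such that $\|\varpi_\ell*h\|_2\le\|h\|_q$ for all $\ell$ and all $h\ge0$ on $G_\ell=(\Z/b^\ell\Z)^d$, with normalised counting measure.
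\end{lemma}

\begin{proof}
Let $\ell=1$ and $h=1+g$ with $g$ of mean zero. The support of $\varpi$ contains $0$ and generates $G_1$, so $\|\varpi*h\|_2^2\le1+\rho\|g\|_2^2$ for some $\rho<1$. By Taylor's formula,
\[
\|h\|_q^2=1+(q-1+O(\|g\|_\infty))\|g\|_2^2
\]
for small $g$, uniformly in $q\in[3/2,2]$. This gives the inequality for small $g$ and $q$ near $2$. On the compact set of the remaining $g$, the inequality is strict for $q=2$, so it persists for $q$ near $2$.

For general $\ell$, the last digit lies in $H=b^{\ell-1}G_\ell\cong G_1$. Put $\tilde h(x)=\|h\|_{L^q(x+H)}$, a function on $G_\ell/H\cong G_{\ell-1}$. The case $\ell=1$ and Minkowski's inequality give $\|\varpi_\ell*h\|_{L^2(x+H)}\le(\varpi_{\ell-1}*\tilde h)(x)$. Now use induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Choose a Schwartz function $\Theta\ge0$ on $\R^d$ with integral $1$, positive on a large cube, and with $\hat\Theta$ supported in $[-1/2,1/2]^d$. By Poisson summation, $\upsilon_\ell(u)=b^{-d\ell}\Theta(b^{-\ell}u)$ is a probability measure on $\Z^d$, and $\hat\upsilon_\ell(\theta)=0$ for $\|\theta\|>b^{-\ell}$.

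Let $h\ge0$ be a bounded function on $\Z^d$ and put $p=2/q-1$. Restrict $h$ to a cube of side $O(b^\ell)$, periodise modulo $b^\ell$, and apply Lemma~\ref{lem:hyper} and H\"older's inequality. This gives
\begin{equation}\label{eq:local}
b^{-d\ell}\sum_{u\in[0,b^\ell)^d}\Bigl(\sum_w\varpi_\ell(w)h(u+w)\Bigr)^2\lesssim\Bigl(\sum\upsilon_\ell h\Bigr)^{2p}\Bigl(\sum\upsilon_\ell h^2\Bigr)^{1-p}.
\end{equation}
For $W=(J-\ell,J]$, let $\iota(u)=b^{-J}M_nPu\in\T^d$. Define convolution operators on $\T^d$ by
\[
T_Wf(x)=\sum_u\varpi_\ell(u)f(x+\iota(u)),\qquad U_Wf(x)=\sum_u\upsilon_\ell(u)f(x+\iota(u)).
\]
Apply \eqref{eq:local} to $h(u)=f(x+\iota(u))$, integrate over $x$, and use H\"older's inequality again. For continuous $f\ge0$ we obtain
\begin{equation}\label{eq:window}
\|T_Wf\|_2\le C\|f\|_2^{1-p}\|U_Wf\|_2^p .
\end{equation}

Let $f$ be the product Fej\'er kernel of order $\lfloor1/(10r_n)\rfloor$, and let $I'$ be one half of $I$. Take $M$ disjoint intervals $W_1,\dots,W_M\subset I'$ of length $\lfloor\#I'/M\rfloor$. Let $S\subset\{1,\dots,M\}$ contain each index independently with probability $p$. The operators commute, so repeated use of \eqref{eq:window} gives
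\[
\log\|T_{W_1}\cdots T_{W_M}f\|_2\le M\log C+\mathbb E\log\Bigl\|\prod_{i\in S}U_{W_i}f\Bigr\|_2 .
\]
Suppose that $\#S\ge pM/2$, and that $k\ne0$ is a frequency of $\prod_{i\in S}U_{W_i}f$. Then $(\det P)k$ satisfies the hypothesis of Lemma~\ref{lem:digits} on the intervals $W_i$, $i\in S$, with $\beta=2\alpha$. This is impossible when $\alpha$ is small, with a threshold that does not depend on $M$. So $\prod_{i\in S}U_{W_i}f=1$ for such $S$.

The other sets $S$ have total probability at most $4/(pM)$, and $\log\|f\|_2\lesssim n$. Since $M$ is arbitrary, the law $\nu'$ of $\phi$ on $D^{I'}$ satisfies $\|\nu'*f\|_2\le e^{o(n)}$. The same holds for the law $\nu''$ on the other half of $I$. Hence $\|\nu'*\nu''*f*f\|_\infty\le e^{o(n)}$. Since $f*f\gtrsim r_n^{-d}$ on $B(0,r_n)$, the proposition follows.
\end{proof}

Put
\[
L'=\Bigl\lceil\frac{n(\alpha+\log|\lambda|)}{\log b}\Bigr\rceil,\qquad\theta=\frac{\alpha}{\alpha+\log|\lambda|}.
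\]
Then $r_n$ is comparable to $b^{-\theta L'}$, and $s_0=\hdim K-d\theta$. A cylinder of level $l$ is obtained by prescribing the first $l$ digits.

\begin{lemma}\label{lem:upperdim}
If $\alpha$ is small, then $\hdim(E\cap K)\le s_0$.
\end{lemma}

\begin{proof}
A cylinder of level $L'$ that meets $\E_n$ lies in the set where $\|M_nx-y_n\|\lesssim r_n$. Conditioning on the digits outside $\Omega$ and using Proposition~\ref{prop:upper}, we see that this set has measure at most $r_n^de^{o(n)}$. So there are at most $b^{s_0L'}e^{o(n)}$ such cylinders. For $s>s_0$, the $s$-th powers of their diameters are summable over $n$.
\end{proof}

\section{Lattice points in a cube}\label{sec:cube}

The only integers within distance less than $3/2$ of $1/2$ are $0$ and $1$. A choice between two digits at each position is therefore a lattice point in an open cube of side $3$. The following theorem produces such points. It plays the role of an additive basis theorem as in \cite{ALM}, where a logarithmic factor is lost that we cannot afford.

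\begin{theorem}\label{thm:cube}
For every integer $C_0\ge2$ there are $m_0$ and $C$ with the following property. Let $\Gamma\subset\R^N$ be a lattice. Let $\mathcal R\subset\Gamma\cap\Z^N$ be a finite set, forming a matrix whose rows and columns have $\ell^1$ norm at most $C_0$. Assume the following.
\begin{itemize}
\item[(H)] If $k\ge1$, $\pi\colon\Gamma\to\Z^k$ is a surjective homomorphism, and $\pi(r)\ne0$ for fewer than $m_0k$ vectors $r\in\mathcal R$, then the $k\times N$ matrix of $\pi$ has a $k\times k$ minor of modulus at least $e^{-k/100}$.
\end{itemize}
Then for every $y\in\R^N$ and every finite non-empty $U\subset[-1,1]^N$, there is $x\in y+\Gamma$ with
\[
|x|<\tfrac32\qquad\text{and}\qquad\max_{u\in U}|\langle u,x\rangle|\le CN^{2/3}(\log(2\#U))^{1/3}.
\]
\end{theorem}

We construct a plurisubharmonic function with an isolated pole and controlled growth, and apply H\"ormander's estimate. The pole comes from minimising a functional of valuations. The decisive numerical fact is that $e<3$.

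The tools are borrowed from algebraic geometry. Isolating a pole is the standard approach to Fujita's freeness conjecture \cite{AS}. Bases adapted to valuations are used as in \cite{BJ}, our functional is a finite version of the one in \cite{HanLi}, and the uniqueness argument is modelled on \cite{XZ}. Related methods were applied to lattice polytopes in \cite{BB}.

\subsection{Valuations}

Let $\G=\operatorname{Hom}(\Gamma,\C^*)$, with identity $\one$, characters $z^\gamma$ and coordinate ring $\C[\Gamma]$. Unless stated otherwise, a \emph{valuation} is a quasi-monomial valuation $v\ge0$ on $\C[\Gamma]$ whose centre, the zero set of the prime ideal $\{v>0\}$, contains $\one$. The trivial valuation is allowed. We write $a(v)\ge0$ for the log discrepancy; see \cite{JM} for these notions. Note that $v(z^\gamma)=0$.

For a non-zero ideal $\mathfrak a$, let $|\mathfrak a|^2$ be the sum of the squared moduli of a set of generators. Let $\lct(\mathfrak a)$ be the supremum of those $c$ for which $|\mathfrak a|^{-2c}$ is integrable near $\one$. We use three known facts.

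\begin{itemize}
\item[(V1)] \cite[Chapter 9]{La}, \cite{JM}. Let $p_i\ge0$. If $\sum p_iv(\mathfrak a_i)\le a(v)$ for all $v$, then $\prod|\mathfrak a_i|^{-2cp_i}$ is integrable near $\one$ for all $c<1$. If $\sum p_iv(\mathfrak a_i)>a(v)$ for some $v$, then $\prod|\mathfrak a_i|^{-2p_i}$ is not integrable near $\one$. Also $\lct(\mathfrak a)=\min_va(v)/v(\mathfrak a)$ when $\mathfrak a$ vanishes at $\one$.
\item[(V2)] \cite{DK}. The map $f\mapsto\lct(f)$ is lower semicontinuous on the non-zero elements of any finite-dimensional subspace of $\C[\Gamma]$.
\item[(V3)] The summation formula for multiplier ideals \cite{JoM}. If $c<\lct(\sum_i\mathfrak a_i)$, then there are $c_i\ge0$ with sum $c$ such that $\prod|\mathfrak a_i|^{-2c_i}$ is integrable near $\one$.
\end{itemize}

For a finite list $f=(f_i)$ of non-zero functions, put
\[
P(f)=\Bigl\{\,p\ge0:\sum p_iv(f_i)\le a(v)\text{ for all }v\,\Bigr\}.
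\]

\begin{lemma}\label{lem:dual}
Let $\lambda_i\ge0$, and suppose that $\sum p_i\lambda_i\le a$ for all $p\in P(f)$. Then there is a valuation $v$ with $a(v)\le a$ and $v(f_i)\ge\lambda_i$ for all $i$.
\end{lemma}

\begin{proof}
Discard the indices with $\lambda_i=0$. Suppose first that the $\lambda_i$ are rational. Choose $M>0$ such that the numbers $n_i=M/\lambda_i$ are integers, and let $\mathfrak a$ be generated by the $f_i^{n_i}$. If $c<\lct(\mathfrak a)$, then (V3) gives $(n_ic_i)\in P(f)$, so $Mc\le a$. Hence $\lct(\mathfrak a)\le a/M$. A valuation computing this threshold, scaled so that $v(\mathfrak a)=M$, has the required properties.

In general, approximate the $\lambda_i$ from below. Retract the resulting valuations to monomial valuations on one fixed log resolution of $\prod f_i$. This preserves the values $v(f_i)$ and does not increase $a(v)$ \cite{JM}. Such monomial valuations with $a(v)\le a$ form a finite union of compact simplices, so we can pass to a limit.
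\end{proof}

In particular, given $v$, $v'$ and a finite list, some valuation is at least $v+v'$ on that list and has log discrepancy at most $a(v)+a(v')$.

\subsection{An extremal valuation}

Let $\kappa$ be a large integer depending only on $C_0$, and put
\[
m_0=\kappa^2,\qquad\Delta=4C_0m_0,\qquad\epsilon=\frac1{1000\Delta}.
\]
We then choose integers $\varrho$, $t_0$ and $m$, in this order, each large in terms of $\Gamma$, $\mathcal R$, $U$ and the previous ones. Define
\[
\Phi(x)=\max_{u\in U}|\langle u,x\rangle|,\qquad\Psi(x)=\kappa\sum_j(|x_j|-1.45)_+^2,
\]
and let $\sigma=N^{2/3}(\log(2\#U))^{1/3}$.

The dual Sudakov inequality \cite[Section 3.3]{LT} says that a Euclidean ball of radius $\rho$ is covered by $\exp(C(\rho\,\mathbb E\Phi(g)/\sigma)^2)$ translates of $\{\Phi\le\sigma\}$, where $g$ is a standard Gaussian vector. Here $\mathbb E\Phi(g)\le\sqrt{2N\log(2\#U)}$. So there is a finite set $\mathcal C=-\mathcal C$ with $\log\#\mathcal C\le C\sigma$ such that the sets $\{\Phi(x-c)\le\sigma\}$, $c\in\mathcal C$, cover $[-2,2]^N$.

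For $c\in\mathcal C$, integers $s,t\ge0$ and $\gamma\in\Gamma$, let
\[
F_{c,s,t}(\gamma)=\begin{cases}e^{-\Psi(\gamma/m)}&\text{if }|\gamma|\le1.48m+\varrho t\text{ and }\Phi(\gamma/m-c)\le\sigma+s,\\0&\text{otherwise.}\end{cases}
\]

For finite $S\subset\Gamma$, let $V(S)$ be the span of the $z^\gamma$ with $\gamma\in S$. A basis $(f_i)$ of $V(S)$ is \emph{adapted} to $v$ if $v(\sum c_if_i)=\min\{v(f_i):c_i\ne0\}$ for all coefficients. Put
\[
Z_v(S)=\sum_ie^{-v(f_i)/m}
\]
for an adapted basis. This is the minimum of the same sum over all spanning families. Hence $Z_v$ is monotone, subadditive and invariant under translations of $S$.

For finitely supported $F\ge0$, put $Z_v(F)=\int_0^\infty Z_v(\{F>h\})\,dh$. Then
\begin{equation}\label{eq:sub}
F\le\sup_iw_iF_i(\,\cdot-\gamma_i)\quad\Longrightarrow\quad Z_v(F)\le\sum_iw_iZ_v(F_i).
\end{equation}
Finally, define
\[
Z(v)=\sum_{c\in\mathcal C}\sum_{s\ge0}\sum_{t=0}^{t_0}e^{-\epsilon(s+t)}Z_v(F_{c,s,t})=\sum_{S\in\mathcal S}\omega_SZ_v(S)
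\]
and $H(v)=\log Z(v)+a(v)$. Here $\mathcal S$ is the finite family of non-empty superlevel sets that occur, and $\omega_S>0$ is the total weight of $S$.

\begin{lemma}\label{lem:min}
The functional $H$ attains its minimum. Any two minimisers agree on $V(S)$ for every $S\in\mathcal S$.
\end{lemma}

\begin{proof}
We have $Z_v(S)\ge1$, so $a(v_j)$ is bounded along a minimising sequence $v_j$. Choose orthonormal bases of the spaces $V(S)$ adapted to $v_j$, and list them together as $f^{(j)}$. After passing to a subsequence, $f^{(j)}\to f$ and $a(v_j)\to a$.

Let $p\in P(f)$ and $c<1$ be rational. Applying (V2) to a product of powers gives $cp\in P(f^{(j)})$ for large $j$. Hence the numbers $v_j(f_i^{(j)})$ are bounded, and their limits $\lambda_i$ along a subsequence satisfy $\sum p_i\lambda_i\le a$ on $P(f)$. Lemma~\ref{lem:dual} now gives a minimiser.

Let $v$ and $v'$ be minimisers. Two filtrations of a vector space have a common adapted basis, so choose bases adapted to both. Apply Lemma~\ref{lem:dual} to $(v+v')/2$ on these bases. Minimality forces equality in the Cauchy--Schwarz inequality, so $v-v'$ is constant on all the basis elements. Both valuations have minimum $0$ on each basis, so the constant is $0$.
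\end{proof}

Fix a minimiser $v$ and write $Z=Z(v)$. Given adapted bases $(f_{S,i})$, we use the probability vector
\[
p_{S,i}=Z^{-1}\omega_Se^{-v(f_{S,i})/m}.
\]

Let $Y$ be the centre of $v$. For $x\in Y$, the translate of $v$ by $x^{-1}$ has a centre containing $\one$ and the same value of $H$. By Lemma~\ref{lem:min}, the filtration of each $V(S)$, $S\in\mathcal S$, is invariant under translation by $Y$. It is therefore invariant under the closed subgroup generated by $Y$, which is a subtorus because $Y$ is irreducible and contains $\one$. Let $\pi\colon\Gamma\to\Z^{k_0}$ be the restriction of characters to this subtorus. Then
\begin{equation}\label{eq:ker}
v(z^\gamma-1)>0\qquad\text{for }\gamma\in\ker\pi.
\end{equation}

Let $\tilde v(f)$ be the minimum of $v$ over the $\pi$-homogeneous components of $f$. By Gauss's lemma, $\tilde v$ is a valuation in the algebraic sense, and $\tilde v\le v$. The invariance just proved shows that $\tilde v=v$ on $V(S)$ for $S\in\mathcal S$. We define $Z_{\tilde v}$ as above, and it satisfies \eqref{eq:sub}.

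\begin{lemma}\label{lem:growth}
Let $\Gamma'\subset\Gamma$ be a subgroup such that $\pi(\Gamma')$ has rank $k\ge1$. For every finite $B\subset\Gamma'$,
\[
\sum_{S\in\mathcal S}\omega_SZ_{\tilde v}(S+B)\ge\frac{\#\pi(B)}{(2.72m)^k}\,Z.
\]
\end{lemma}

\begin{proof}
Choose $\gamma_1,\dots,\gamma_{k_0}\in\Gamma$ whose images form a basis of $\Z^{k_0}$, with the first $k$ images spanning the saturation of $\pi(\Gamma')$. Let $R_0$ be the group ring of $\ker\pi+\sum_{i>k}\Z\gamma_i$, and put $X_i=z^{\gamma_i}$ for $i\le k$. Then $\C[\Gamma]=R_0[X^{\pm1}]$, and the graded ring of $\tilde v$ is $(\operatorname{gr}R_0)[X^{\pm1}]$. For $f\neq0$, let $o(f)$ be the order of vanishing at $X=(1,\dots,1)$ of the initial form of $f$.

We first show that for any adapted bases,
\begin{equation}\label{eq:mean}
\sum_{S,i}p_{S,i}\,o(f_{S,i})\le km.
\end{equation}
Up to a monomial factor, each basis element is a finite sum $f=\sum_\nu g_\nu(X-1)^\nu$ with $g_\nu\in R_0$. Here $\tilde v(f)=\min\tilde v(g_\nu)$, and $o(f)$ is the least $|\nu|_1$ for which the minimum is attained.

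Apply Lemma~\ref{lem:dual} to the list of all the non-zero $g_\nu$ and the $X_i-1$. Since $\lct(X_i-1)=1$, for each $\delta>0$ we get $v'$ with
\[
v'(g_\nu)\ge v(g_\nu),\qquad v'(X_i-1)\ge\delta,\qquad a(v')\le a(v)+k\delta.
\]
For small $\delta$, it follows that $v'(f)\ge v(f)+\delta o(f)$ for each basis element. The first order term in $H(v')\ge H(v)$ gives \eqref{eq:mean}.

The degree $\lambda$ part of $\operatorname{gr}V(S)$ is spanned by elements $gX^\nu$ with $g\in\operatorname{gr}^\lambda R_0$. Let $\rho_\lambda(S)$ be the dimension of the span of these $g$, and put
\[
w=Z^{-1}\sum_S\omega_S\sum_\lambda\rho_\lambda(S)e^{-\lambda/m}.
\]
In degree $\lambda$, the condition $o\ge j$ has codimension at most $\rho_\lambda(S)(j+k)^k/k!$. Choose the bases so that they are also adapted to $o$ in each degree. Then the $p$-probability that $o<j$ is at most $w(j+k)^k/k!$. Summing over $j$ and using $k!\ge((k+1)/e)^k$, we find that the left side of \eqref{eq:mean} is at least
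\[
\frac k{k+1}\Bigl(\frac{k!}w\Bigr)^{1/k}-(k+1)\ge\frac ke\,w^{-1/k}-(k+1).
\]
Hence $w\ge(2.72m)^{-k}$, since $m$ is large.

Finally, choose $\rho_\lambda(S)$ elements of $V(S)$ with initial forms $g_lX^{\nu_l}$ of degree $\lambda$, where the $g_l$ are linearly independent. By \eqref{eq:ker}, the initial form of $z^\gamma$ is $X^{\pi(\gamma)}$ for $\gamma\in\Gamma'$. Multiplying by the $z^\gamma$, $\gamma\in B$, shows that the degree $\lambda$ part of $\operatorname{gr}V(S+B)$ has dimension at least $\rho_\lambda(S)\#\pi(B)$. The lemma follows on summing.
\end{proof}

\subsection{The centre is a point}

We use sets $B$ of the following kind.

\begin{lemma}\label{lem:tube}
Given a lattice $\Lambda\subset\R^l$ and $\mathcal J_0\ge1$, there is $\varrho_0$ with the following property. Let $\pi'\colon\Lambda\to\Z^k$ be surjective. Let $e_1,\dots,e_k$ be orthonormal, and suppose that $\mathcal J=|\det(\pi'e_i)|$ is at least $2^{-l}$ times its largest value over all orthonormal frames. Let $B_R$ consist of the points of $\Lambda$ within distance $\varrho_0$ of the box $\sum_i[0,R]e_i$. Then, as $R\to\infty$,
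\[
\#\pi'(B_R)\ge(1-o(1))\min\{\mathcal J,\mathcal J_0\}R^k.
\]
\end{lemma}

\begin{proof}
Let $V_0$ be the span of $\Lambda_0=\ker\pi'$, and let $O\subset V_0$ be the ball of radius $\varrho_0/2$. If $O$ covers $V_0/\Lambda_0$, then $\pi'(B_R)$ contains all integer points in the image of the box, and we are done.

Otherwise, the image of $O$ contains at least $c\varrho_0$ disjoint embedded balls of a fixed radius, placed along a minimising geodesic. The projection of the box to $V_0^\perp$ has volume at least $2^{-l}R^k$. So the image of the box plus $O$ in $\R^l/\Lambda_0$ has volume at least $c'\varrho_0R^k$, where $c'>0$ depends only on $\Lambda$. For large $\varrho_0$ this image is covered by $\#\pi'(B_R)$ fundamental cells of $\Lambda$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:point}
The centre of $v$ is $\{\one\}$.
\end{lemma}

\begin{proof}
Suppose that $k_0\ge1$. We contradict Lemma~\ref{lem:growth} by covering $S+B$ efficiently.

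\emph{A covering estimate.} Let $1\le k\le N$. We claim that
\begin{equation}\label{eq:shift}
\sum_{c,s}\sum_{t\le t_0}e^{-\epsilon(s+t)}Z_{\tilde v}(F_{c,s+\Delta k+1,t+1})\le e^{k/250}Z.
\end{equation}
The terms with $t<t_0$ contribute at most $e^{\epsilon(\Delta k+2)}Z$. For large $m$, each $F_{c,s,t_0+1}$ is at most twice the supremum of $2^N$ lattice translates of $\max_{c'}F_{c',0,0}$; use one shift of size $O(\varrho t_0)$ for each orthant. By \eqref{eq:sub}, $Z_{\tilde v}(F_{c,s,t_0+1})\le2^{N+1}Z$. So the terms with $t=t_0$ contribute at most $Z/1000$ when $t_0$ is large. This proves \eqref{eq:shift}.

Let $B\subset\Gamma$ be finite and lie within distance $\varrho/2$ of $m\mathcal B$, for some $\mathcal B\subset\R^N$. Suppose that we have countably many vectors $\tau$ with weights $w_\tau$ such that the following holds. For all $t\le t_0$, all $|x|\le1.48+\varrho t/m$ and all $\beta\in\mathcal B$, there is $\tau$ for which $x'=x+\beta-\tau$ satisfies
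\begin{equation}\label{eq:move}
|x'|\le1.48+\varrho t/m,\qquad|x'-x|_1\le\Delta k,\qquad e^{-\Psi(x)}\le w_\tau e^{-\Psi(x')}.
\end{equation}
Choose $\gamma_\tau\in\Gamma$ within distance $\varrho/2$ of $m\tau$. Then, for large $m$,
\[
\max_{\gamma\in B}F_{c,s,t}(\,\cdot-\gamma)\le e^{1/1000}\sup_\tau w_\tau F_{c,s+\Delta k+1,t+1}(\,\cdot-\gamma_\tau).
\]
The superlevel sets of the left side are the sets $\{F_{c,s,t}>h\}+B$. If $B$ and $k$ are as in Lemma~\ref{lem:growth}, that lemma, \eqref{eq:sub} and \eqref{eq:shift} give
\begin{equation}\label{eq:contra}
\#\pi(B)\le(2.72m)^ke^{k/200}\sum_\tau w_\tau .
\end{equation}

Below we apply Lemma~\ref{lem:tube} with $\mathcal J_0=\kappa^N$ to finitely many possible lattices. Thus $\varrho$ can be chosen independently of $\pi$ and $m$. We let $R\to\infty$ with $m$ fixed.

\emph{Case 1: $\pi(r)\ne0$ for fewer than $m_0k_0$ vectors $r\in\mathcal R$.} Take $\Gamma'=\Gamma$ and $k=k_0$. Let $I$ be the set of columns of a largest $k\times k$ minor of $\pi$. By the Cauchy--Binet formula, Lemma~\ref{lem:tube} applies to the coordinate vectors indexed by $I$. With (H), it gives a set $B$ with $\#\pi(B)\ge(1-o(1))e^{-k/100}R^k$, where $\mathcal B=[0,R/m]^I$.

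Choose $\tau\in2.9\,\Z^I$ so that the $I$-coordinates of $x'$ lie in $[-1.45,1.45]$. Then \eqref{eq:move} holds with $w_\tau=1$, and $(1+o(1))(R/(2.9m))^k$ vectors $\tau$ are needed. Now \eqref{eq:contra} gives $2.9\le2.72\,e^{0.015}$, which is false.

\emph{Case 2: $\pi(r)\ne0$ for at least $m_0k_0$ vectors $r\in\mathcal R$.} Among these vectors, take a minimal non-empty set $\mathcal R'$ with $\#\mathcal R'\ge m_0\operatorname{rank}\pi(\mathcal R')$. Let $k$ be this rank. By minimality, $\#\mathcal R'=m_0k$, and no subset has more than $m_0$ times its rank elements. By Edmonds' matroid partition theorem \cite{Ed}, $\mathcal R'$ splits into $m_0$ sets, each of which is mapped by $\pi$ to $k$ independent vectors.

Let $\iota\colon\R^{\mathcal R'}\to\R^N$ send each basis vector to the corresponding $r$. It has Euclidean operator norm at most $C_0$. Its image is supported on a set $J$ of at most $C_0m_0k$ coordinates. Let $\Gamma'=\iota(\Z^{\mathcal R'})$ and $\pi'=\pi\iota$.

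In a basis of $\pi(\Gamma')$, the matrix of $\pi'$ consists of $m_0$ non-singular integer blocks $B_l$. Let $e_1,\dots,e_k$ be an orthonormal basis of $(\ker\pi')^\perp$. Minkowski's determinant inequality gives
\[
|\det(\pi'e_i)|=\det\Bigl(\sum_lB_lB_l^t\Bigr)^{1/2}\ge m_0^{k/2}=\kappa^k.
\]
So Lemma~\ref{lem:tube} gives $B\subset\Gamma'$ with $\#\pi(B)\ge(1-o(1))(\kappa R)^k$, where $\mathcal B=\iota(\sum_i[0,R/m]e_i)$.

Let $x$ and $\beta=\iota(\sum\beta_ie_i)$ be given. Round each $\beta_i$ at random, without bias, to an adjacent multiple of $1/(C_0\sqrt\kappa)$. Let $\beta'\in\R^N$ be the resulting point. Then $u=\beta-\beta'$ has mean zero and $|u|_2^2\le k/\kappa$. The Hessian of $\Psi$ is at most $2\kappa$, so some rounding has $\Psi(x+u)\le\Psi(x)+k$.

For $j\in J$ with $|x_j+u_j|>1.48$, let $n_j$ be an integer nearest to $x_j+u_j$. For all other $j$, let $n_j=0$. Put $\tau=\beta'+(n_j)$. If $n_j\ne0$, then $|x'_j|\le1/2$ and $(|x_j+u_j|-1.45)^2\ge|n_j|/2000$. Also $|x'-x|_1\le2|u|_1+2\#J\le\Delta k$. Thus \eqref{eq:move} holds with
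\[
w_\tau=\exp\Bigl(k-\frac\kappa{2000}\sum_j|n_j|\Bigr).
\]
For large $\kappa$ we have $(1+3e^{-\kappa/2000})^{C_0m_0}\le2$. Summing over $\beta'$ and $(n_j)\in\Z^J$ gives
\[
\sum w_\tau\le(1+o(1))(2eC_0\sqrt\kappa\,R/m)^k .
\]
Now \eqref{eq:contra} gives $\sqrt\kappa\le15C_0$, which is false for large $\kappa$.

Hence $k_0=0$, that is, $Y=\{\one\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Fix adapted bases, and put $\psi_0=m^{-1}\sum p_{S,i}\log|f_{S,i}|^2$. For any valuation $v'$, apply Lemma~\ref{lem:dual} to $v+\delta v'$ and let $\delta\to0$. Minimality of $v$ gives
\begin{equation}\label{eq:lc}
m^{-1}\sum p_{S,i}\,v'(f_{S,i})\le a(v').
\end{equation}
Comparison with $(1-\delta)v$ shows that equality holds for $v'=v$.

Next we bound the growth of $\psi_0$. Write $|z^\gamma|=e^{\langle\vartheta,\gamma\rangle}$ with $\vartheta=\vartheta(z)\in\R^N$, and let $h_Q$ denote the support function of a compact convex set $Q$. Then $\psi_0\le2h_Q(\vartheta)+O(1)$, where $Q$ is the Minkowski sum
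\[
Q=m^{-1}\sum_{S,i}p_{S,i}\operatorname{conv}S.
\]
Give $(c,s,t)$ the probability $Z^{-1}e^{-\epsilon(s+t)}Z_v(F_{c,s,t})$. By convexity, every $x\in Q$ satisfies
\[
|x|\le1.49,\qquad\Phi(x-\mathbb Ec)\le\sigma+\mathbb Es.
\]

The map $z\mapsto z^{-1}$ preserves $H$. By Lemma~\ref{lem:min}, $Z_v(F_{c,s,t})=Z_v(F_{-c,s,t})$, and so $\mathbb Ec=0$. Moreover, $F_{c,s,t}\le\max_{c'}F_{c',0,t}$, so \eqref{eq:sub} gives
\[
\mathbb Ee^{\epsilon s/2}\le\frac{\#\mathcal C}{1-e^{-\epsilon/2}}.
\]
By Jensen's inequality, $\mathbb Es\le C\sigma$ with $C$ depending only on $C_0$. Thus all points of a small neighbourhood $Q'$ of $Q$, which we take compact and convex, satisfy the two inequalities of the theorem. It remains to show that $Q'$ meets $y+\Gamma$.

Let $\gamma_1,\dots,\gamma_N$ be a basis of $\Gamma$. For $0<\delta\ll\delta_1\ll1$, put
\begin{multline*}
\psi=(1-\delta)\psi_0-2\langle\vartheta,y\rangle+\delta_1\log\sum_i|z^{\gamma_i}-1|^2\\
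+\delta_1\log\sum_i(|z^{\gamma_i}|^2+|z^{-\gamma_i}|^2).
\end{multline*}
This function is plurisubharmonic, the last term is smooth and strictly plurisubharmonic, and $\psi\le2h_{Q'-y}(\vartheta)+O(1)$.

By \eqref{eq:lc} and (V1), $e^{-\psi}$ is locally integrable on a punctured neighbourhood of $\one$. By Lemma~\ref{lem:point}, $v$ is positive on the maximal ideal of $\one$. Since equality holds in \eqref{eq:lc} for $v$, and $\delta\ll\delta_1$, (V1) shows that $e^{-\psi}$ is not integrable near $\one$.

We use H\"ormander's theorem in the following form \cite{De}. On a Stein manifold of dimension $N$, if $i\partial\bar\partial\psi$ dominates a K\"ahler form, then every $\bar\partial$-closed $(N,1)$-form in $L^2(e^{-\psi})$ is $\bar\partial$ of an $(N,0)$-form in $L^2(e^{-\psi})$. We trivialise the canonical bundle of $\G$ by an invariant form.

Let $\chi$ be a smooth function with small support that equals $1$ near $\one$. Solve $\bar\partial u=\bar\partial\chi$ with $\int|u|^2e^{-\psi}<\infty$, the integral being over Haar measure. Near $\one$ the function $u$ is holomorphic, so $u(\one)=0$. Hence $f=\chi-u$ is holomorphic on $\G$ and not identically zero, and $\int|f|^2e^{-2h_{Q'-y}(\vartheta)}<\infty$.

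Let $z^\gamma$ occur in the Laurent series of $f$. Parseval's identity gives
\[
\int_{\R^N}e^{2\langle\vartheta,\gamma\rangle-2h_{Q'-y}(\vartheta)}\,d\vartheta<\infty.
\]
This forces $\gamma\in Q'-y$.
\end{proof}

\section{Lower bound on Hausdorff dimension}\label{sec:lower}

We return to the notation of Section~\ref{sec:upper}. Split $\Omega$ into three intervals $\Omega_0,\Omega_1,\Omega_2$, each of length at least $\eta L/4$, with $\#\Omega_0$ divisible by $(\#D)^2$.

\subsection{Existence of solutions}

For $y\in\T^d$, let
\[
X(y)=\{\,a\in D^{\Omega_0}:\|\phi(a)-y\|\le r_n/2\,\}.
\]

\begin{lemma}\label{lem:exist}
Let $\alpha$ be small and $n$ large. Let $\mathcal U$ be a finite non-empty family of functions $u\colon\Omega_0\times D\to[-1,1]$ such that $\sum_{a\in D}u(j,a)=0$ for all $j$. For every $y$ there is $a\in X(y)$ with
\[
\max_{u\in\mathcal U}\Bigl|\sum_ju(j,a_j)\Bigr|\lesssim n^{2/3}(\log(2\#\mathcal U))^{1/3}.
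\]
\end{lemma}

\begin{proof}
Cut $\Omega_0$ into consecutive groups of $(\#D)^2$ positions. In each group, assign all the pairs in $D\times D$ to the positions in a random order, independently between groups. Write $(a_j^0,a_j^1)$ for the pair at $j$. By Hoeffding's inequality and a union bound, we can fix an assignment for which
\[
\max_{u\in\mathcal U}\Bigl|\sum_j\bigl(u(j,a_j^0)+u(j,a_j^1)\bigr)\Bigr|\lesssim n^{2/3}(\log(2\#\mathcal U))^{1/3}.
\]
Put $\delta_j=a_j^1-a_j^0$, $\rho=r_n/3$ and
\[
\Gamma=\Bigl\{\,(\xi,w)\in\Z^{\Omega_0}\times\R^d:\rho w\equiv\sum_j\xi_jb^{-j}M_n\delta_j\pmod{\Z^d}\,\Bigr\}.
\]
Choose $w_0\in\R^d$ with $\rho w_0\equiv\phi(a^0)-y$. A point of $\Gamma+(-\frac12,\dots,-\frac12,w_0)$ of norm less than $3/2$ has all $\xi_j\in\{0,1\}$, and then $(a_j^{\xi_j})\in X(y)$. The lemma therefore follows from Theorem~\ref{thm:cube}, applied with the vectors $\frac12(u(j,a_j^1)-u(j,a_j^0))_j$ extended by zeros, once we have checked (H).

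In each group choose $d$ \emph{marked} positions whose $\delta_i$ are linearly independent. For each $j$ outside the first group there is an integer relation
\[
c_jb^{-j}\delta_j=\sum_ic_{ji}b^{-i}\delta_i,\qquad c_j\ne0,
\]
where $i$ runs over the marked positions of the preceding group and the coefficients are bounded. It defines a vector $\mathbf r_j\in\Gamma$ with $w=0$. Let $\mathcal R$ be the set of these vectors. The constant $C_0$, and hence $m_0$, depends only on $b$ and $D$.

Let $\pi$ and $k$ be as in (H), and let $\Xi$ be the lattice of linear forms generated by the rows of $\pi$. Each $\chi\in\Xi$ is integer valued on $\Gamma$. So it has the form
\[
\chi(\xi,w)=\sum_j\chi_j\xi_j-\rho\langle\mathbf k,w\rangle,\qquad\mathbf k\in\Z^d,\quad\chi_j\equiv b^{-j}\langle M_n^t\mathbf k,\delta_j\rangle\pmod 1.
\]
Split $\Omega_0$ into $m_1=\lceil100m_0\log C_0\rceil$ intervals of nearly equal length, each a union of groups. One of them, say $W$, contains at most $m_0k/m_1$ positions $j$ with $\pi(\mathbf r_j)\ne0$. Hence
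\[
\Xi_1=\{\,\chi\in\Xi:\chi(\mathbf r_j)=0\text{ for }j\in W\,\}
\]
has corank $k'\le m_0k/m_1$ in $\Xi$. For $\chi\in\Xi_1$, the relations show that there is $\vartheta\in\R^d$ with $\chi_j=b^{-j}\langle\vartheta,\delta_j\rangle$ at all marked positions of $W$.

Map $\Xi_1$ to $\R^{2d}$ by $-\rho\mathbf k$ together with the $\chi_i$ at the marked positions of the first group of $W$. Let $\Xi_0$ be the kernel. Its elements are integer vectors, since they have $\mathbf k=0$.

We claim that every non-zero vector in the image has norm greater than $2d$. Suppose that $\chi$ has an image of norm at most $2d$. Then $|\mathbf k|\lesssim e^{\alpha n}$, and $|\chi_i|\lesssim b^{-\#W}$ at the marked positions of the last group of $W$. Let $J$ be the first position of that group, and let $q$ be the determinant of its marked vectors $\delta_i$. Then
\[
\|b^{-J}M_n^tq\mathbf k\|\lesssim b^{-\#W}.
\]
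For small $\alpha$, Lemma~\ref{lem:digits} with $M=1$ forces $\mathbf k=0$. The $\chi_i$ in the last group are then integers, so they vanish. Hence $\vartheta=0$, and the claim follows.

Let $k''\le2d$ be the rank of the image, and choose a largest $k''\times k''$ minor of a basis of it. By Cramer's rule, on the image every coordinate is a combination of the chosen ones with coefficients of modulus at most $1$. The claim and Minkowski's convex body theorem then show that this minor has modulus at least $1$.

Now evaluate a basis of $\Xi$ adapted to $\Xi_0\subset\Xi_1\subset\Xi$ on the following $k$ vectors:
\begin{itemize}
\item $k'$ of the $\mathbf r_j$, $j\in W$, that are independent on $\Xi/\Xi_1$;
\item the $k''$ coordinate vectors just chosen;
\item $k-k'-k''$ coordinate vectors that are independent on $\Xi_0$.
\end{itemize}
The resulting matrix is block triangular, and each diagonal block has determinant of modulus at least $1$. Expanding the $\mathbf r_j$ in coordinate vectors, we find a minor of $\pi$ of modulus at least $C_0^{-k'}\ge e^{-k/100}$. This is (H).
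\end{proof}

\subsection{The number of solutions}

In this subsection $H$ denotes Shannon entropy, $\mathrm I$ denotes mutual information, and $h=\log\#D$.

\begin{lemma}\label{lem:classes}
Let $\alpha$ be small and $\varepsilon>0$. There is $M$ such that the following holds for large $n$ and all $y$. There are a random element $x$ of $X(y)$ and a partition $\Omega_0=I_1\cup\dots\cup I_M$ with
\[
\sum_{i=1}^MH(x|_{I_i})\ge h\#\Omega_0-\varepsilon n.
\]
\end{lemma}

\begin{proof}
Let $R\subset\Omega_0$ contain each position independently with probability $1/M$. Put each position in a class $I_i$ chosen uniformly and independently. By the chain rule, the expected value of $\sum_iH(x|_{I_i})$ is at least $\mathbb E_R\sum_jH(x_j\mid x|_R)$.

A \emph{predictor} $q$ assigns a positive probability vector $q_{j,R,\xi}$ on $D$ to each $j$, $R$ and $\xi\in D^R$. Its loss at $a$ is
\[
\mathcal L(a,q)=-\mathbb E_R\sum_j\log q_{j,R,a|_R}(a_j).
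\]
We have $\mathbb E_R\sum_jH(x_j\mid x|_R)=\inf_q\mathbb E\mathcal L(x,q)$. The right side is linear in the law of $x$ and convex in $q$ before taking the infimum. By the minimax theorem, it is enough to find, for each $q$, some $a\in X(y)$ with $\mathcal L(a,q)\ge h\#\Omega_0-\varepsilon n/2$.

Let $\mathcal U$ consist of the functions $u(j,a)=q_{j,R,\xi}(a)-1/\#D$ with $\#R\le2\#\Omega_0/M$. Then $\log\#\mathcal U\lesssim n(\log M)/M$, and the larger sets $R$ have total probability $o(1)$. Since $-\log t\ge h-\#D\,(t-1/\#D)$ for $t>0$, the element given by Lemma~\ref{lem:exist} has the required loss when $M$ is large.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $\alpha$ be small. Uniformly in $y\in\T^d$,
\[
\#\{\,a\in D^\Omega:\|\phi(a)-y\|<r_n\,\}\ge(\#D)^{\#\Omega}\,r_n^d\,e^{-o(n)}.
\]
\end{proposition}

\begin{proof}
Let $Q=\lceil n^2/r_n\rceil$, $G=(Q^{-1}\Z/\Z)^d$ and $g=\log\#G=d\alpha n+o(n)$. Define $\tilde\phi$ like $\phi$, with each term rounded to a nearest point of $G$. Then $\|\tilde\phi-\phi\|\le r_n/10$.

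Fix $\varepsilon>0$. We consider random elements $x=(x_0,x_1,x_2)$ of $D^{\Omega_0}\times D^{\Omega_1}\times D^{\Omega_2}$ such that $\|\tilde\phi(x)-y\|\le0.6r_n$ and
\begin{equation}\label{eq:inv}
H(x_1,x_2\mid x_0)\ge h(\#\Omega_1+\#\Omega_2)-g-o(n).
\end{equation}
To get one, take $(x_1,x_2)$ uniform on a largest fibre of $\tilde\phi$, say over $y'$. Take $x_0\in X(y-y')$ independently, together with a partition $I_1,\dots,I_M$, as in Lemma~\ref{lem:classes}. We now make the classes nearly independent, using the conditional copies of Zhang and Yeung \cite{ZY}.

Split $x_0=(x',x'')$ into its restrictions to one class and to the complement of that class. Put
\[
z=(\tilde\phi(x',x_1),\tilde\phi(x'',x_2)).
\]
The sum of the two components takes $O(n^{2d})$ values. Together with Proposition~\ref{prop:upper}, this gives
\begin{align*}
H(z\mid x_0)\le H(z)&\le g+o(n),\\
H(x_1\mid z,x')&\le h\#\Omega_1-g+o(n),\\
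H(x_2\mid z,x'')&\le h\#\Omega_2-g+o(n).
\end{align*}
By the chain rule, the three leftmost terms add up to at least the left side of \eqref{eq:inv}. So all these inequalities are equalities up to $o(n)$. In particular, $\mathrm I(z;x_0)=o(n)$.

Now make $(x',x_1)$ and $(x'',x_2)$ conditionally independent given $z$, keeping the joint law of each with $z$. The law of $\tilde\phi(x)$ is unchanged. For the new law,
\begin{gather*}
\mathrm I(x';x'')\le\mathrm I(x';z)=o(n),\\
H(z\mid x_0)\ge H(z)-\mathrm I(z;x')-\mathrm I(z;x'')=g-o(n),\\
H(x_1,x_2\mid x_0)=H(z\mid x_0)+H(x_1\mid z,x')+H(x_2\mid z,x'').
\end{gather*}
Thus \eqref{eq:inv} still holds.

Do this for $I_1,\dots,I_M$ in turn. Step $i$ preserves the law on $I_i$ and the law on $I_1\cup\dots\cup I_{i-1}$, and leaves mutual information $o(n)$ between them. By induction, at the end
\[
H(x_0)\ge\sum_iH(x_0|_{I_i})-o(n)\ge h\#\Omega_0-\varepsilon n-o(n).
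\]
With \eqref{eq:inv}, this gives $H(x)\ge h\#\Omega-g-\varepsilon n-o(n)$. Every value of $x$ satisfies $\|\phi(x)-y\|<r_n$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{The dimension}\label{sec:final}

Since $K$ lies in no hyperplane, there is $t$ such that every slab of width $b^{-t}$ misses some cylinder of level $t$. Iterating, we find $c_0>0$ such that every slab of width $\delta$ has $\mu$-measure $O(\delta^{c_0})$. We fix $\eta=\min\{\eta_0,c_0/(4d)\}$. We also require $\alpha_0$ to be so small that $\theta\le c_0/(4d)$ and $s_0>0$.

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is Lemma~\ref{lem:upperdim}. For the lower bound we work in the symbolic space $D^{\mathbb N}$, and write $|C|=b^{-l}$ for a cylinder $C$ of level $l$.

Let $l_n=L-\lfloor\eta L\rfloor$. Conditioning on the digits outside $\Omega$ and using Proposition~\ref{prop:lower}, we get $\mu(\E_n\mid C)\ge r_n^de^{-o(n)}$ for all cylinders $C$ of level $l_n$. Define a probability measure on $\E_n$ by
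\[
\nu_n=\sum_{C\text{ of level }l_n}\mu(C)\,\mu(\,\cdot\mid C\cap\E_n).
\]
Then $\nu_n(C)=\mu(C)$ for cylinders of level at most $l_n$. For all cylinders,
\begin{equation}\label{eq:nu}
\nu_n(C)\le e^{o(n)}r_n^{-d}\mu(C)\,\mu(\E_n\mid C).
\end{equation}

Some row of $M_n$ has length comparable to $b^L$. So inside a cylinder of level $l\ge L$, the set $\E_n$ lies in $O(1)$ slabs of width $O(b^{-L'})$. Hence
\[
\mu(\E_n\mid C)\lesssim\begin{cases}r_n^{c_0}&\text{if }l_n<l\le L,\\b^{-c_0(L'-l)}&\text{if }L<l\le L'.\end{cases}
\]
By the choice of $\eta$ and $\alpha_0$, both bounds are $O(r_n^{d(1-l/L')})$. For $l>L'$ this last bound is trivial. Therefore \eqref{eq:nu} gives $\nu_n(C)\le e^{o(n)}|C|^{s_0}$ for all cylinders of level greater than $l_n$.

Fix $0<s<s_0$ and a cylinder $C$. For large $n$, it follows that
\[
\nu_n(C')/\nu_n(C)\le(|C'|/|C|)^s\qquad\text{for all cylinders }C'\subset C.
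\]
Thus, for large $n$,
\begin{equation}\label{eq:content}
\sum_i|C_i'|^s\ge|C|^s\quad\text{whenever cylinders }C_i'\subset C\text{ cover }\E_n\cap C.
\end{equation}

We finish with a form of Falconer's large intersection argument \cite{Fa}. Suppose that $\hdim(E\cap K)<s$. Then all digit sequences representing points of $E\cap K$ are covered by cylinders $C_i$ with $\sum|C_i|^s<1$. Call a cylinder $C$ \emph{light} if it lies in no $C_i$ and $\sum_{C_i\subset C}|C_i|^s<|C|^s$. The whole space is light.

Let $C$ be light. Each maximal non-light cylinder $C'\subset C$ satisfies $|C'|^s\le\sum_{C_i\subset C'}|C_i|^s$. These cylinders are disjoint, so $\sum|C'|^s<|C|^s$. By \eqref{eq:content}, they do not cover $\E_n\cap C$ when $n$ is large. Since $\E_n$ is open, $\E_n\cap C$ contains a light cylinder of arbitrarily high level.

Repeating this along increasing values of $n$, we get a sequence that represents a point of $E\cap K$ and lies in no $C_i$. This is a contradiction, so $\hdim(E\cap K)\ge s_0$.

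For countably many sets, take $s$ below all the numbers $s_0$, and visit each set infinitely often in the last construction.
\end{proof}

\end{document}
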